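# Families of supersingular surfaces and hypersurfaces in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Supersingular K3 surfaces move in families in every characteristic. We prove that this stops at geometric genus two. If a family of surfaces with $p_g\ge 2$ has large monodromy and generically immersive period map, then over an open subset of the base that does not depend on $p$ it has only finitely many supersingular members in each characteristic $p$. Up to projective equivalence, the same holds for smooth hypersurfaces of dimension $n\ge2$ and degree $d\ge3$, if four pairs $(n,d)$ are excluded. This settles the generic form of a question of de Jong, previously known only under a restriction on the crystalline lattice. The proof constructs a horizontal flag in de Rham cohomology and applies the Ax–Schanuel theorem.

*Mathematics Subject Classification:* 14G17, 14F30, 14D07, 14J70

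*Keywords and phrases:* Supersingular surfaces, $F$-crystals, period maps

## Introduction

**(0.1)** Call a smooth projective $n$-fold in characteristic $p$ *supersingular* if its $n$th crystalline cohomology has $n/2$ as its only slope. Supersingular K3 surfaces and abelian surfaces vary in non-trivial families for every $p$; see [2], [12], [11]. The standard families of general type, such as the inseparable covers $z^p=f(x,y)$, have numerical invariants that grow with $p$. De Jong [8] asked what happens if the invariants are fixed: are there infinitely many primes for which there is a one-parameter family of supersingular quintic surfaces?

**(0.2)** The best result we know on this question is due to Urbanik and Yang [16, §1.1]. Let $H$ be the second crystalline cohomology, modulo torsion, of a supersingular surface over an algebraically closed field $k$. They call the surface *$p$-torsion* if the cokernel of $H^{\varphi=p}\otimes W(k)\to H$ is killed by $p$. They prove that, away from a proper closed subset of the moduli space whose complex fibre is a union of special loci, one-parameter families of $p$-torsion supersingular quintics exist for only finitely many $p$. They also treat surfaces of other degrees, and curves of genus at least $16$.

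The purpose of this paper is to prove such a statement with no condition on the lattice, for all families of surfaces with $p_g\ge2$ and large monodromy, and for hypersurfaces of any dimension.

Let $\mathcal H$ be the $\mathbb Z$-scheme of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$. In $\mathcal H\otimes\mathbb F_p$, let $\Sigma_p$ be the union of the components of the supersingular locus that have dimension greater than $\dim \mathrm{PGL}_{n+2}$. These are the components along which the hypersurface really varies. Let $\Sigma\subset \mathcal H$ be the Zariski closure of $\bigcup_p\Sigma_p$.

**(0.3) Main theorem.** — (i) *Let $K\subset \mathbb C$ be a number field, and let $S$ be a smooth scheme of finite type over $O_K[1/N]$ with $S_{\mathbb C}$ irreducible. Let $X\to S$ be a smooth projective family of surfaces with $p_g\ge2$. Assume that the period map of $H^2$ is generically an immersion. Assume also that the connected algebraic monodromy group is the special orthogonal group of the transcendental lattice of a very general fibre. Then there is a non-empty open $U\subset S$ such that, for every $p$, only finitely many points of $U(\overline{\mathbb F}_p)$ have a supersingular fibre.*

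(ii) *Let $n\ge2$ and $d\ge3$, with $(n,d)\ne(2,3),(2,4),(3,3),(4,3)$. Then $\Sigma\ne\mathcal H$. More precisely, $\Sigma(\mathbb C)$ contains no Hodge-generic point.*

**(0.4)** In case (ii) it follows that, in each characteristic, the supersingular hypersurfaces outside $\Sigma$ form finitely many projective equivalence classes. Unirational surfaces are supersingular [14], so the same holds for unirational surfaces of degree $d\geq 5$ outside $\Sigma$.

The theorem does not determine $\Sigma$. It therefore answers de Jong's question, in the negative, only on the complement of a fixed proper closed subset, whose complex fibre lies in the Hodge locus. We make no assertion about families inside that subset. The condition $p_g\ge2$ cannot be omitted; see (6.4).

**(0.5)** Quintic surfaces show where the difficulty lies. They have $40$ moduli, and their primitive Hodge numbers are $(4,44,4)$. Along a supersingular family the $F$-isocrystal is locally constant, but the crystalline lattice moves, and its position relative to the Tate classes is not known. A Tate class gives a horizontal line in $F^1H^2_{\mathrm{dR}}$, which amounts to only four conditions on the period. Moreover, independent Tate classes may become dependent modulo $p$.

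Instead of reducing classes, we reduce a complete isotropic flag of the isocrystal. The result is a complete flag, whatever the position of the lattice. We show that it imposes at least $88$ conditions on the period of a quintic.

**(0.6)** The passage from characteristic $p$ to the complex period map, by means of jets and functional transcendence, is the method of Urbanik [15] and Urbanik–Yang [16]. We give a direct version of it, based on the theorem of Bakker and Tsimerman [3]. The new ingredients are Propositions (3.3) and (1.5). The first has a forerunner in Ogus's description of supersingular K3 crystals [12]. Measuring a lattice against a Frobenius-stable flag is also a familiar step in the study of affine Deligne–Lusztig varieties [7]. For surfaces, the number of conditions we obtain matches Carlson's bound [6] for the dimension of a variation of weight two, which is why (i) needs no numerical hypothesis.

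**(0.7)** Section 1 estimates the codimension of certain unions of Schubert varieties. In Section 2 we state a criterion that applies in any dimension. The horizontal flag is constructed in Section 3, and the criterion is proved in Section 4. Sections 5 and 6 deduce the two parts of the main theorem.

**(0.8)** *Notation.* If $k$ is a perfect field of characteristic $p$, we write $W(k)$ for its ring of Witt vectors and $\sigma$ for the Frobenius of this ring. The unramified extension of $\mathbb Q_p$ of degree $e$ is denoted by $\mathbb Q_{p^e}$.

## 1. Some preliminaries about flags and filtrations

This section is linear algebra. We attach a number to the relative position of a flag and a Hodge filtration, and we show that it is rarely non-negative.

**(1.1)** Fix $n\ge1$. Let $V$ be a vector space of dimension $r$ over a field of characteristic different from $2$, with a non-degenerate $(-1)^n$-symmetric form. For odd $n$, put $G=\mathrm{Sp}(V)$ and $\ell=r/2$. For even $n$, assume $r\ge5$ and put $G=\mathrm{SO}(V)$ and $\ell=\lfloor (r-1)/2\rfloor$. In both cases $G$ is absolutely almost simple.

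By a *flag* we mean a chain $W_1\subset\dots\subset W_\ell$ of totally isotropic subspaces with $\dim W_j=j$. Its stabilizer in $G$ is a Borel subgroup. By a *Hodge filtration* we mean a chain $V=F^0\supset\dots\supset F^{n+1}=0$ with $(F^i)^\perp=F^{n+1-i}$.

**(1.2)** *Definition.* — For a subspace $E\subset V$ and a flag $W$, put
$$
\deg_F(E)=\sum_{i\ge1}\dim(E\cap F^i)-\frac n2\dim E,\qquad 
\Delta(W,F)=\sum_{j=1}^{\ell}\epsilon_j\deg_F(W_j).
$$
Here all $\epsilon_j$ equal $2$, except that $\epsilon_\ell=1$ if $r$ is odd.

Both functions are upper semicontinuous in families.

**(1.3)** Fix the Hodge numbers $h^i=\dim F^i/F^{i+1}$, and let $m=\lfloor r/2\rfloor$. List the numbers $i-n/2$, each with multiplicity $h^i$, as $\pm a_1,\dots,\pm a_m$, with an extra $0$ if $r$ is odd. The *level* is $L=2\max|a_j|$.

We take as positive roots of $G$ the $x_i\pm x_j$ with $i<j$, together with the $2x_i$ if $n$ is odd and the $x_i$ if $r$ is odd. The coefficients $\epsilon_j$ are chosen so that
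$$
\sum_{\alpha>0}\alpha=\sum_{j=1}^\ell\epsilon_j\,(x_1+\dots+x_j).\tag{1.3.1}
$$
For $\nu\ge1$ let $\delta_\nu$ be the number of positive roots with $|\alpha(a)|=\nu$. It depends only on the Hodge numbers, and it vanishes for $\nu>L$. Define
$$
c(V)=\min\Big\{\sum_\nu c_\nu\ \Big|\ c_\nu\in\mathbb Z,\ \ 0\le c_\nu\le\delta_\nu,\ \ \sum_\nu \nu c_\nu\ge\frac12\sum_\nu \nu\delta_\nu\Big\}.\tag{1.3.2}
$$

**(1.4) Lemma.** — *Let $h$ and $h'$ be the Hodge numbers $h^i$ for $i=(n+L)/2$ and $i=(n+L)/2-1$, respectively.*

(i) *If $L=1$ then $c(V)\ge h(h+1)/4$.*

(ii) *If $L=2$ then $c(V)\ge hh'/2$.*

(iii) *If $L\ge3$ then $c(V)\ge (h+h')(h+h'-1)/12$.*

*Proof.* Suppose $L\le2$. The inequalities $c_1+2c_2\ge\delta_1/2+\delta_2$ and $c_2\le\delta_2$ give $c_1+c_2\ge\delta_1/2$. We have $\delta_1=h(h+1)/2$ if $L=1$, and $\delta_1=hh'$ if $L=2$.

Suppose $L\ge3$, and put $u=h+h'$. There are $u$ indices $j$ with $|a_j|\ge L/2-1$. Any two of them satisfy
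$$
|a_i-a_j|+|a_i+a_j|\ge L-2\ge L/3 .
$$
Hence $\sum\nu\delta_\nu\ge u(u-1)L/6$. Now use $\sum c_\nu\ge L^{-1}\sum\nu c_\nu$. ∎

**(1.5) Proposition.** — *Suppose the ground field is $\mathbb C$. Let $\check D$ be a connected component of the variety of Hodge filtrations with the given Hodge numbers. For every flag $W$, the closed subset*
$$
Y_W=\{F\in\check D\mid \Delta(W,F)\ge0\}
$$
*has codimension at least $c(V)$ in $\check D$.*

*Proof.* Let $B\subset G$ be the stabilizer of $W$. The variety $\check D$ is homogeneous under $G$, and $Y_W$ is a finite union of $B$-orbits. We bound the codimension of the orbit of a point $F\in Y_W$.

Choose a maximal torus contained in both $B$ and the stabilizer $P$ of $F$. Its weights on $V$ are distinct. Name them $\pm x_1,\dots,\pm x_m$ (and $0$ if $r$ is odd) in such a way that $W_j$ has weights $x_1,\dots,x_j$. The roots of $B$ are then the positive roots of (1.3).

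Each $F^i$ is a sum of weight spaces. Let $a_j+n/2$ be the largest $i$ such that $F^i$ contains the weight space of $x_j$. Then $\deg_F(W_j)=a_1+\dots+a_j$, so (1.3.1) gives
$$
\Delta(W,F)=\sum_{\alpha>0}\alpha(a).
$$

The roots of $P$ are those with $\alpha(a)\ge0$. The codimension of $B\cdot F$ is the number of roots that occur in neither $B$ nor $P$. After a change of sign, this is the number of positive roots with $\alpha(a)>0$.

Let $c_\nu$ be the number of positive roots with $\alpha(a)=\nu$. The codimension is then $\sum_{\nu\geq 1} c_\nu$, while
$$
0\le\Delta(W,F)=\sum_{\nu\ge1}\nu\,(2c_\nu-\delta_\nu).
$$
Thus $(c_\nu)$ is one of the sequences allowed in (1.3.2). ∎

## 2. The setup

We now fix a family over a ring of finite type over $\mathbb Z$ and state the criterion from which the main theorem will follow.

**(2.1)** Let $R=O_K[1/N]\subset\mathbb C$, where $N$ is even and divisible by the discriminant of $K$. Let $S$ be a smooth $R$-scheme of finite type with $S_{\mathbb C}$ irreducible. Let $f\colon X\to S$ be smooth and projective, with geometrically connected fibres of dimension $n$.

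If $n$ is even, we fix finitely many cohomology classes $z_1,\dots,z_b$ of degree $n$. Each is required to be a product of first Chern classes of line bundles on $X$, and their intersection matrix is required to be non-singular. If $n$ is odd we take $b=0$.

Let $\mathbb V$ be the orthogonal complement of the $z_i$ in the local system $R^nf_*\mathbb Q$ on $S(\mathbb C)$. We assume it is contained in the primitive cohomology, so that the cup product polarizes it, up to sign. If $n$ is even we assume its rank is at least $5$. The notation $G$ and $c(\mathbb V)$ of Section 1 refers to a fibre of $\mathbb V$.

**(2.2)** Let $\mathcal V$ be the orthogonal complement of the $z_i$ in $H^n_{\mathrm{dR}}(X/S)$, with its Gauss–Manin connection $\nabla$. After replacing $S$ by a non-empty affine open subscheme, we may and do assume the following.

- The relative Hodge and de Rham cohomology sheaves of $X/S$ are locally free, and the Hodge–de Rham spectral sequence degenerates.
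- The intersection matrix of the $z_i$ is invertible on $S$, so that $\mathcal V$ is a direct summand with a perfect pairing.
- The $F^i\mathcal V$ are subbundles that give a Hodge filtration, in the sense of (1.1), on every fibre.

The connection induces the differential of the period map,
$$
\theta\colon T_{S/R}\longrightarrow\bigoplus_i\mathrm{Hom}(\mathrm{gr}_F^i\mathcal V,\mathrm{gr}_F^{i-1}\mathcal V).
$$
We write $\rho$ for its generic rank.

**(2.3)** *Definition.* — A *supersingular arc* is a morphism $\gamma\colon\mathrm{Spec}\,k[[t]]\to S$, with $k$ algebraically closed of positive characteristic, such that both geometric fibres of $\gamma^*X$ are supersingular. Its *centre* is $\gamma(0)$. We say that the arc is *moving* if $\theta(\gamma'(0))\ne0$.

**(2.4) Theorem.** — *Assume that the connected algebraic monodromy group of $\mathbb V$ is $G$, and that $\rho\le c(\mathbb V)$. Then the centres of the moving supersingular arcs, taken over all characteristics together, are not Zariski dense in $S$.*

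The proof occupies the next two sections.

## 3. Horizontal flags on supersingular crystals

In this section we fix a supersingular arc $\gamma\colon \mathrm{Spec}\,k[[t]]\to S$ in characteristic $p$. Note that $p$ is odd.

**(3.1)** Let $A=W(k)[[t]]$, and extend $\sigma$ to $A$ by $\sigma(t)=t^p$. As $S$ is smooth over $\mathbb Z$, we can lift $\gamma$ to an $A$-valued point. Let $M$ be the pull-back of $\mathcal V$ to $A$.

By the comparison between de Rham and crystalline cohomology [5], $M$ is an $F$-crystal over $k[[t]]$. Thus it carries the connection $\nabla$, a horizontal perfect pairing, and a horizontal $\sigma$-linear map $\varphi$ with
$$
\langle\varphi x,\varphi y\rangle=p^n\sigma\langle x,y\rangle .
$$
(Frobenius preserves the summand $M$ because it multiplies the $z_i$ by $p^{n/2}$.)

Let $\kappa$ be an algebraic closure of $k((t))$. Let $A\to W(\kappa)$ be the $\sigma$-equivariant lifting of $A\to\kappa$. Then $M_\kappa=M\otimes_AW(\kappa)$ is the corresponding summand of the crystalline cohomology of the geometric generic fibre. We use two known results.

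(a) *An $F$-crystal over $k[[t]]$ that has a single slope, the same at both points, is isogenous to a constant $F$-crystal* (Katz [9, Thm. 2.7.1]). Hence, if $K_0=W(k)[1/p]$ and $D=M[1/p]^{\nabla=0}$, we have
$$
M[1/p]=D\otimes_{K_0}A[1/p].
$$
Here $D$ is an isocrystal over $k$ of slope $n/2$, with a non-degenerate $K_0$-valued pairing.

(b) *If $x\in M_\kappa$ and $\varphi(x)\in p^iM_\kappa$, then $x\bmod p$ lies in $F^i$.* This is part of the theorem of Mazur and Ogus [5, Thm. 8.26]. Its hypotheses are that crystalline cohomology is torsion-free and that the Hodge–de Rham spectral sequence degenerates. They hold by (2.2).

The localization $O=A_{(p)}$ is a discrete valuation ring with residue field $k((t))$. For a $K_0$-subspace $E\subset D$, put
$$
N(E)=\big(E\otimes_{K_0}O[1/p]\big)\cap (M\otimes_AO).
$$
This is a direct summand of $M\otimes_A O$, and it is stable under $\nabla_{d/dt}$. Its reduction modulo $p$ is therefore a horizontal subspace
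$$
\overline E\subset M\otimes_Ak((t)),\qquad \dim\overline E=\dim E .
$$
The operation $E\mapsto\overline E$ preserves inclusions and total isotropy.

**(3.2) Lemma.** — *If $\varphi^e(E)=E$ for some $e\ge1$, then*
$$
\sum_{i=0}^{e-1}\deg_F\big(\overline{\varphi^iE}\big)\ge0 .
$$

*Proof.* The map $A\to W(\kappa)$ extends to $O$. Put $N_i=N(\varphi^iE)\otimes_OW(\kappa)$. This is the direct summand of $M_\kappa$ that spans the same subspace of $M_\kappa[1/p]$ as $\varphi^iE$. In particular $\varphi(N_i)\subset N_{i+1}$ and $N_e=N_0$.

Let $\lambda_i$ be the length of $N_{i+1}/\varphi(N_i)$. The sum of the $\lambda_i$ is the length of $N_0/\varphi^e(N_0)$, which is the valuation of the determinant of $\varphi^e$ on $E$. All slopes are $n/2$, so
$$
\sum_{i=0}^{e-1}\lambda_i=e\cdot\frac n2\cdot\dim E.\tag{3.2.1}
$$

By the theory of elementary divisors, there are bases $(x_j)$ of $N_i$ and $(y_j)$ of $N_{i+1}$ with $\varphi(x_j)=p^{b_j}y_j$, where $b_j\geq 0$ and $\sum_j b_j=\lambda_i$. As $N_i$ is a direct summand, the $x_j\bmod p$ form a basis of $\overline{\varphi^iE}\otimes\kappa$. By (b), $x_j\bmod p$ lies in $F^{b_j}$. It follows that
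$$
\sum_{\nu\ge1}\dim\big(\overline{\varphi^iE}\cap F^\nu\big)\ \ge\ \sum_{\nu\ge1}\#\{j\mid b_j\ge\nu\}=\lambda_i .
$$
Summing over $i$ and subtracting (3.2.1) gives the assertion. ∎

**(3.3) Proposition.** — *The $k[[t]]$-module $\gamma^*\mathcal V$ has a flag $W_1\subset\dots\subset W_\ell$ of totally isotropic horizontal direct summands such that $\Delta(W,F)\ge0$ at the generic point.*

*Proof.* Since $D$ has slope $n/2$, the space $D_0=\{x\in D\mid\varphi^2x=p^nx\}$ is a $\mathbb Q_{p^2}$-form of $D$. On $D_0$ the pairing is fixed by $\sigma^2$, so it takes values in $\mathbb Q_{p^2}$.

We claim that $D_0\otimes_{\mathbb Q_{p^2}}\mathbb Q_{p^e}$ contains a flag for some even $e$. In the alternating case this is clear. In the symmetric case, pass to the maximal unramified extension of $\mathbb Q_p$, in which all units are squares. A diagonal form in at least three variables over this field has two coefficients whose valuations have the same parity, so it is isotropic. We can therefore split off $\ell$ hyperbolic planes, and these are defined over a finite extension.

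We obtain a flag $E_1\subset\dots\subset E_\ell$ in $D$ that is stable under $\varphi^e$. For every $i$, the subspaces $\overline{\varphi^iE_j}$ form a horizontal flag $W^{(i)}$ in $\gamma^*\mathcal V\otimes k((t))$. By Lemma (3.2),
$$
\sum_{i=0}^{e-1}\Delta(W^{(i)},F)=\sum_{j=1}^\ell\epsilon_j\sum_{i=0}^{e-1}\deg_F\big(\overline{\varphi^iE_j}\big)\ge0 .
$$
Choose $i$ with $\Delta(W^{(i)},F)\ge0$. The intersections $W_j=W^{(i)}_j\cap\gamma^*\mathcal V$ have the required properties. ∎

## 4. From supersingular arcs to the complex period map

The conclusion of Proposition (3.3) no longer involves Frobenius, and it makes sense in characteristic zero. We show that it cannot hold along a moving formal arc through a very general complex point, and then deduce Theorem (2.4). The assumptions of that theorem are in force throughout.

**(4.1)** We recall the Ax–Schanuel theorem [3, Thm. 1.1]. For this we may pass to a finite étale cover of $S_{\mathbb C}$ on which the monodromy lies in $G$. Let $\mathcal D\subset\check D$ be the period domain of $G$, and let $\Gamma\subset S(\mathbb C)\times\check D$ be the graph of the multivalued period map. A *weak Mumford–Tate subdomain* is the orbit of a point $x\in\mathcal D$ under the real points of a normal $\mathbb Q$-subgroup of the Mumford–Tate group of $x$.

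The theorem says the following. *Let $Z\subset S_{\mathbb C}\times\check D$ be an algebraic subvariety, and let $C$ be an irreducible analytic component of $Z\cap\Gamma$ with*
$$
\operatorname{codim}C<\operatorname{codim}Z+\operatorname{codim}\Gamma .
$$
*Then the projection of $C$ to $S(\mathbb C)$ lies in the inverse image of a proper weak Mumford–Tate subdomain.*

**(4.2) Lemma.** — *Let $s\in S(\mathbb C)$ be a Hodge-generic point at which $\theta$ has rank $\rho$, and let $\Phi$ be a branch of the period map near $s$. Let $Y\subset\check D$ be a closed algebraic subset of codimension at least $\rho$. If $\gamma$ is a formal arc centred at $s$ such that $\Phi\circ\gamma$ lies in $Y$, then $\Phi\circ\gamma$ is constant.*

*Proof.* Near $s$, the map $\Phi$ is a submersion onto a manifold $\Omega$ of dimension $\rho$. Suppose $\Phi\circ\gamma$ is not constant. By the analytic Nullstellensatz, $\Omega\cap Y$ has positive dimension at $\Phi(s)$. So the germ of $\Phi^{-1}(Y)$ at $s$ has an irreducible component $C_0$ with
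$$
\dim C_0>\dim S_{\mathbb C}-\rho .
$$
In particular $\Phi$ is not constant on $C_0$.

Let $Y'$ be an irreducible component of $Y$ that contains $\Phi(C_0)$. Apply (4.1) to $Z=S_{\mathbb C}\times Y'$ and to a component $C$ that contains the graph of $\Phi|_{C_0}$. The inequality on codimensions holds because $\operatorname{codim}Y'\ge\rho$. We find that $\Phi(C_0)$ lies in the union of countably many translates of a proper weak Mumford–Tate subdomain. It therefore lies in one of them, say $H(\mathbb R)\cdot x$.

Every point of $H(\mathbb R)\cdot x$ has Mumford–Tate group contained in that of $x$. One of these points is $\Phi(s)$, whose Mumford–Tate group is $\mathbb G_m\cdot G$. Hence $H$ is normal in $\mathbb G_m\cdot G$. It does not contain $G$, because the subdomain is proper. So $H$ is central and $\Phi(C_0)$ is a point, a contradiction. ∎

**(4.3)** Let $\mathcal B\to S$ be the scheme of flags in $\mathcal V$, and let $\mathcal Y\subset\mathcal B$ be the reduced closed subscheme on which $\Delta\ge0$. For $q\ge1$, a $q$-jet of $\mathcal Y/R$ with values in an $R$-algebra $R'$ is a morphism
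$$
\mathrm{Spec}\,R'[t]/(t^{q+1})\to\mathcal Y .
$$
It gives a jet $\gamma$ of $S$ and a flag $W$ in $\gamma^*\mathcal V$. We impose two conditions.

(1) The maps $W_j\to(\gamma^*\mathcal V/W_j)/(t^q)$ induced by $\nabla_{d/dt}$ are zero.

(2) The vector $\theta(\gamma'(0))$ is nowhere zero.

The first condition is closed and the second is open. Together they define an $R$-scheme $J_q$ of finite type. There are truncation maps $J_{q+1}\to J_q$, and maps $J_q\to S$ given by $\gamma\mapsto\gamma(0)$.

Let $\gamma$ be a moving supersingular arc. Proposition (3.3) lifts it to a $k[[t]]$-point of $\mathcal B$ whose generic point lies in $\mathcal Y$. This point factors through $\mathcal Y$, and its truncations satisfy (1) and (2). Consequently:

*The centre of a moving supersingular arc lies in the image of $J_q$ for every $q$.*

**(4.4)** *Proof of Theorem* (2.4). The image of $J_q$ in $S$ is constructible. By (4.3) it suffices to find a $q$ for which this image does not contain the generic point of $S$. Suppose there is no such $q$.

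Choose a Hodge-generic point $s\in S(\mathbb C)$ over the generic point of $S$. This is possible because only countably many proper closed analytic subsets have to be avoided. The fibres $J_{q,s}$ are non-empty schemes of finite type over $\mathbb C$.

We claim that $\varprojlim J_{q,s}(\mathbb C)$ is non-empty. The images of the $J_{q,s}$ in $J_{1,s}$ form a decreasing sequence of non-empty constructible sets. Their closures stabilize, and since $\mathbb C$ is uncountable the sets have a common $\mathbb C$-point. Replace the $J_{q,s}$ by their fibres over this point, and repeat the argument in $J_{2,s}$, then in $J_{3,s}$, and so on. This proves the claim.

An element of the inverse limit is a $\mathbb C[[t]]$-point of $\mathcal Y$. It consists of an arc $\gamma$ centred at $s$ with $\theta(\gamma'(0))\ne0$, and a horizontal flag $W$ along $\gamma$.

Trivialize $\mathcal V$ near $s$ by horizontal sections. As we are in characteristic zero, $W$ becomes a constant flag, and the Hodge filtration becomes the arc $\Phi\circ\gamma$ in $\check D$. This arc has non-zero derivative and lies in $Y_W$. By Proposition (1.5), the codimension of $Y_W$ is at least $c(\mathbb V)\ge\rho$. This contradicts Lemma (4.2). ∎

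## 5. Proof of the main result: surfaces

For surfaces with $p_g\ge2$, the inequality required in Theorem (2.4) is automatic. The reason is the following bound of Carlson [6], whose short proof we include.

**(5.1) Lemma.** — *For a polarized variation of Hodge structure of weight two with Hodge numbers $(h,h',h)$ and $h\ge2$, the period map has rank at most $hh'/2$.*

*Proof.* The image of the differential is a subspace $T\subset\mathrm{Hom}(H^{2,0},H^{1,1})$. Flatness of the connection gives
$$
\langle\xi x,\eta y\rangle=\langle\eta x,\xi y\rangle\qquad(\xi,\eta\in T,\ \ x,y\in H^{2,0}).
$$
For a subset $I$ of a basis of $H^{2,0}$, let $\tau(I)$ be the dimension of the space of restrictions of elements of $T$ to the span of $I$. The displayed relation says that the pairs $(\xi x,\xi y)$ form an isotropic subspace of the symplectic space $H^{1,1}\oplus H^{1,1}$. Hence $\tau(x,y)\le h'$.

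For three basis vectors we have
$$
\tau(x,y,z)\le\tau(x,y)+\tau(y,z)-\tau(y),\qquad \tau(x,y,z)\le\tau(y)+\tau(x,z).
$$
Adding these gives $\tau(x,y,z)\le3h'/2$. Since $h\ge2$, the basis can be divided into pairs and at most one triple, and the lemma follows. ∎

**(5.2)** We prove part (i) of the main theorem. We may assume $\dim S_{\mathbb C}>0$. We may also enlarge $K$ and replace $S$ by a non-empty connected étale $S$-scheme, because the desired finiteness passes from an open subset to its image.

We can thus suppose that the rational Néron–Severi group of the geometric generic fibre has a basis $z_1,\dots,z_b$ given by line bundles on $X$. After shrinking $S$ we are in the situation of Section 2, with $\mathbb V$ the transcendental part. We can also suppose that $\theta$ is injective at every point.

The Hodge numbers of $\mathbb V$ are $(h,h',h)$ with $h=p_g\ge2$. Since $\theta\neq0$ we have $h'\geq 1$, so the rank of $\mathbb V$ is at least $5$. Lemmas (5.1) and (1.4) give
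$$
\rho\le hh'/2\le c(\mathbb V).
$$
By Theorem (2.4) there is a non-empty open $U\subset S$ that contains no centre of a moving supersingular arc.

The supersingular locus in $U\otimes_{\mathbb Z}\overline{\mathbb F}_p$ is closed, by Grothendieck's specialization theorem [9, Thm. 2.3.1]. If it were infinite, it would contain a curve. Completing this curve at a smooth point would give a supersingular arc with $\gamma'(0)\ne0$. As $\theta$ is injective, this arc would be moving, contrary to the choice of $U$. ∎

## 6. Proof of the main result: hypersurfaces

We now take $(n,d)$ as in part (ii) of the main theorem, and we let $\mathbb V$ be the primitive cohomology of the universal hypersurface. We first check the numerical condition. We then apply Theorem (2.4) to the components of $\Sigma$.

**(6.1)** Put $\beta=\dim\mathrm{PGL}_{n+2}$ and
$$
\mu=\dim\mathcal H_{\mathbb C}-\beta=\binom{n+d+1}{d}-(n+2)^2 .
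$$
For the pairs under consideration, $\mu\ge11$.

We use Griffiths's description of $\mathbb V$ and Macaulay's theorem; see [17, Chap. 6]. The Jacobian ring $Q$ of a smooth complex hypersurface has Hilbert series $(1+x+\dots+x^{d-2})^{n+2}$. This polynomial is symmetric and unimodal, of degree $\omega=(n+2)(d-2)$. Let $v\in\{0,\dots,d-1\}$ be congruent to $-n-2$ modulo $d$. The non-zero Hodge components of $\mathbb V$ are
$$
Q_v,\ Q_{v+d},\ \dots,\ Q_{\omega-v},
$$
so the level is $L=(\omega-2v)/d$.

The normal space to the $\mathrm{PGL}_{n+2}$-orbit is $Q_d$, which has dimension $\mu$, and $\theta$ is given by multiplication. If $L\ge1$, the map $Q_d\to\mathrm{Hom}(Q_v,Q_{v+d})$ is injective.

**(6.2) Lemma.** — *We have $L\ge1$ and $c(\mathbb V)\ge\mu$.*

*Proof.* If $L=0$ then $\omega\le2d-2$, that is, $nd\le2n+2$. This forces $(n,d)=(2,3)$, which is excluded.

If $L=1$ then $n$ is odd and $\omega\le3d-2$, that is, $(n-1)d\le2n+2$. Apart from the excluded pair $(3,3)$, this leaves $(3,4)$ and $(5,3)$. In these cases $(h,\mu)$ equals $(30,45)$ and $(21,35)$, respectively. In both, $h(h+1)/4\ge\mu$.

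Now let $L\ge2$. Then $d\le v+d\le\omega/2$, so unimodality gives
$$
h'=\dim Q_{v+d}\ge\dim Q_d=\mu .
$$
If $L=2$ and $h=1$, then $v=0$ and $(n+2)(d-2)=2d$. This gives the excluded pairs $(2,4)$ and $(4,3)$. If $L=2$ and $h\ge2$, then $c(\mathbb V)\ge h'\ge\mu$ by Lemma (1.4). If $L\ge3$, the same lemma gives $c(\mathbb V)\ge\mu(\mu+1)/12\ge\mu$. ∎

**(6.3)** We prove part (ii) of the main theorem. By (6.1) and (6.2), the kernel of $\theta$ has dimension $\beta$ at every point of $\mathcal H_{\mathbb Q}$. Hence the same is true at every point over $\mathbb Z[1/N]$, for a suitable $N$.

By Beauville [4], the monodromy group of $\mathbb V$ has finite index in the isometry group of the primitive lattice. Since $L\geq1$, the group $G(\mathbb R)$ is non-compact. So the connected algebraic monodromy group is $G$, by Borel's density theorem.

Suppose that $\Sigma(\mathbb C)$ contains a Hodge-generic point. Let $Z$ be an irreducible component of $\Sigma$, with its reduced structure, that contains this point. Let $K$ be the algebraic closure of $\mathbb Q$ in the function field of $Z$. After enlarging $N$, we can find a dense open $S\subset Z$ that is smooth over $O_K[1/N]$, satisfies (2.2), and meets no other component of $\Sigma$. For a suitable embedding $K\subset\mathbb C$, the closure of $S_{\mathbb C}$ contains our Hodge-generic point. Therefore $\mathbb V$ has the same generic Mumford–Tate group over $S_{\mathbb C}$ as over $\mathcal H_{\mathbb C}$.

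We claim that the centres of the moving supersingular arcs are dense in $S$. A non-empty open $U\subset S$ is open in $\Sigma$, so it meets some $\Sigma_p$. Choose an $\overline{\mathbb F}_p$-point of $U$ at which the reduced scheme $\Sigma_p$ is smooth. The tangent space of $\Sigma_p$ at this point has dimension greater than $\beta$, so it contains a vector that is not killed by $\theta$. Any arc in $\Sigma_p\cap U$ with this tangent vector is a moving supersingular arc. This proves the claim.

In particular $\theta$ does not vanish on $S$, so $1\le\rho\le\mu$. As the period map of $S_{\mathbb C}$ is not constant, its monodromy is infinite. By André's theorem [1, Thm. 1], the connected algebraic monodromy group is normal in the derived group of the generic Mumford–Tate group. That derived group is $G$, which is almost simple, so the connected monodromy group equals $G$.

By Lemma (6.2) we have $\rho\le c(\mathbb V)$. Theorem (2.4) now contradicts the claim. Thus $\Sigma(\mathbb C)$ has no Hodge-generic point, and in particular $\Sigma\ne\mathcal H$. This completes the proof of the main theorem. ∎

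To obtain the statement in (0.4), recall that our hypersurfaces have finite stabilizers in $\mathrm{PGL}_{n+2}$ in every characteristic [10]. All orbits therefore have dimension $\beta$. A geometric component of the supersingular locus that is not contained in $\Sigma$ is stable under $\mathrm{PGL}_{n+2}$ and has dimension $\beta$. It is therefore a single orbit.

**(6.4)** *Remark.* — For cubic surfaces $\Sigma=\mathcal H$, since all of them are supersingular. The same equality holds for quartic surfaces. Indeed, the quartics of Picard number $20$ over $\overline{\mathbb Q}$ are Zariski dense, and each has supersingular reduction at infinitely many primes [13]. The supersingular locus has codimension at most $10$ at each of its points [2], whereas $\mu=19$. So all these reductions lie in $\Sigma$. Restricting the universal quartic to a slice transverse to the orbits, we see that part (i) of the main theorem fails for $p_g=1$. For cubic threefolds and cubic fourfolds our numerical condition fails, and we make no claim.
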